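# The Isaacs–Navarro conjectures for blocks of maximal defect

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a Sylow $p$-subgroup of a finite group $G$, where $p\ge 11$. We show that there is a bijection between the irreducible characters of $p'$-degree of $G$ and of $\mathbf N_G(P)$ that respects Brauer correspondence of blocks, preserves degrees modulo $p$ up to sign, and commutes with the field automorphisms considered by Isaacs and Navarro. Thus their Conjectures B and D hold simultaneously for all blocks of maximal defect. The same is true for $p=5$ and $p=7$ unless $G$ involves one of finitely many simple groups.

## 1. Introduction and Theorem A

Fix a prime $p$, a finite group $G$ and a Sylow $p$-subgroup $P$, and put $N=\mathbf N_G(P)$. Write $\mathrm{Irr}_{p'}(G)$ for the set of irreducible characters of degree prime to $p$.

I. M. Isaacs and G. Navarro [IN] proposed four refinements of the McKay equality $|\mathrm{Irr}_{p'}(G)|=|\mathrm{Irr}_{p'}(N)|$. Conjecture A counts only the characters of degree $\pm k$ modulo $p$, and Conjecture C counts only those fixed by a suitable field automorphism. Conjectures B and D are the corresponding statements for a block and its Brauer correspondent. Isaacs and Navarro proved B and D for cyclic defect groups, and they suggested that the conditions on degrees and on fields might be imposed together.

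The McKay equality is now a theorem of M. Cabanes and B. Späth [CS4], and L. Ruhstorfer and A. A. Schaeffer Fry [RS] have proved Conjecture C. The Alperin–McKay conjecture is known for $p=2$ [R], and its inductive condition is known for blocks of maximal defect in type A [CS2].

The degree congruences have been established for particular families. These include symmetric and alternating groups and their covers [F], [Na], [Gr], and $p$-solvable groups, where A. Turull [T] obtained B and D together. G. Malle [Ma] found bijections with degree congruences for groups of Lie type, and Späth [S2] reduced Conjecture B to a condition on simple groups. Here we consider arbitrary finite groups, with no restriction on the structure of $P$.

Congruences between algebraic integers will be taken modulo a fixed maximal ideal $\mathfrak p$ containing $p$. Call an automorphism $\sigma$ of $\overline{\mathbb Q}$ *admissible* if it fixes the $p'$-roots of unity and the $p$th roots of unity. For odd $p$, the restrictions of these automorphisms to a cyclotomic field form a cyclic $p$-group. They are exactly the automorphisms in Conjectures C and D.

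**Theorem A.** *Let $p\ge 11$. There are a bijection $\chi\mapsto\chi'$ from $\mathrm{Irr}_{p'}(G)$ onto $\mathrm{Irr}_{p'}(N)$, commuting with all admissible automorphisms, and signs $\epsilon_\chi$ such that*
$$\chi(x)\equiv\epsilon_\chi\,\chi'(x)\qquad\text{for all }x\in\mathbf C_G(P).$$
*This also holds for $p=5$ and $p=7$, provided that $G$ involves no group with noncyclic Sylow $p$-subgroups from the following list: the sporadic groups, ${}^2F_4(2)'$, $G_2(4)$, $\mathrm P\Omega_8^+(2)$, $F_4(2)$ and ${}^2E_6(2)$.*

The congruence controls both the degree and the block of $\chi'$, and so we obtain the following.

**Corollary B.** *Under the same hypotheses, let $B$ be a $p$-block of $G$ with defect group $P$ and Brauer correspondent $b$. Let $k$ be prime to $p$ and let $\sigma$ be admissible. Then $B$ and $b$ contain equally many $\sigma$-fixed characters of degree congruent to $\pm k$ modulo $p$.*

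Since $|G:N|\equiv1 \pmod p$, this is the combination of Conjectures B and D for blocks of maximal defect. Summing over these blocks gives the combination of Conjectures A and C.

For example, $\mathrm{SL}(2,11)$ has two $11$-blocks of maximal defect, with degrees $1,10,10,12,12,5,5$ and $10,10,10,12,12,6,6$. Each of the two Brauer correspondents has degrees $1,1,1,1,1,5,5$.

We do not prove Conjecture B in full. Our argument says nothing about blocks of smaller defect, we do not treat $p\le3$, and we have not checked the excluded groups for $p=5,7$.

The proof depends on the classification of finite simple groups, and on [CS4], [RS] and [T]. Sections 2 and 3 give a reduction to simple groups, following the outline of Isaacs, Malle and Navarro [IMN]. In Section 4 we adjust the known bijections for groups of Lie type so that they satisfy our congruence. Section 5 deals with the other simple groups.

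## 2. Blocks

From now on $p\ge5$. For $\chi\in\mathrm{Irr}_{p'}(G)$, let $\chi^\natural$ be the function $x\mapsto\chi(x)/\chi(1)$ on $\mathbf C_G(P)$, reduced modulo $\mathfrak p$. If $N\subseteq H\subseteq G$ and $\psi\in\mathrm{Irr}_{p'}(H)$, we write $\chi\sim\psi$ when $\chi^\natural=\psi^\natural$ and $\chi(1)\equiv\pm\psi(1)$. This is the congruence in Theorem A, and Corollary B follows from the next lemma.

**(2.1) Lemma.** *We have $\chi^\natural=\psi^\natural$ if and only if the blocks of $\chi$ and $\psi$ have the same Brauer correspondent in $N$. Distinct functions of the form $\chi^\natural$ are linearly independent.*

*Proof.* Let $\mathcal K$ be a class of $G$. If $\mathcal K$ misses $\mathbf C_G(P)$, then $p$ divides $|\mathcal K|$, and the reduced central character of $\chi$ vanishes on its sum. Otherwise $\mathcal K\cap\mathbf C_G(P)$ is a single $N$-class $x^N$, with $|\mathcal K|\equiv|x^N|\not\equiv0$, and the value is $|x^N|\chi^\natural(x)$. The first assertion now follows from the description of Brauer correspondence by the Brauer homomorphism. The second holds because distinct algebra homomorphisms to a field are linearly independent. ∎

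We also need to follow the relation $\sim$ through induction. If $P\subseteq T\subseteq G$ and $\tau$ is a character of $T$, extended by zero, then
$$\tau^G(x)\equiv\sum_{n\in (N\cap T)\backslash N}\tau(nxn^{-1})\qquad(x\in\mathbf C_G(P)).\tag{1}$$
Indeed, the terms in the induction formula are constant on the $P$-orbits on $T\backslash G$, and the fixed cosets are those meeting $N$.

Now let $K$ be a finite group with Sylow $p$-subgroup $R$, and let $\Gamma$ be the stabilizer of $R$ in $\mathrm{Aut}(K)$. Let $M\supseteq\mathbf N_K(R)$ be a $\Gamma$-stable subgroup. Suppose that $\theta\in\mathrm{Irr}_{p'}(K)$ and $\theta'\in\mathrm{Irr}_{p'}(M)$ are afforded by unitary representations $\rho$ and $\rho'$. For $m\in\mathbf N_K(R)$, let $c_m\in\Gamma$ be conjugation by $m$. A matrix $A$ *implements* $\alpha\in\Gamma$ on $\rho$ if $A\rho(y)A^{-1}=\rho(\alpha(y))$ for all $y$.

Assume for the moment that $\Gamma_\theta=\Gamma_{\theta'}$, and let $Y$ be the image of this group in $\mathrm{Out}(K)$. A *link* is an extension $w$ of $\theta\times\overline{\theta'}$ to $(K\times M)\rtimes\Gamma_\theta$ in which $c_m$ acts as $(m,m)$ does, for all $m\in\mathbf N_K(R)$. Each $\alpha\in\Gamma_\theta$ then acts as $A\otimes\overline{A'}$, where $A$ and $A'$ implement $\alpha$ on $\rho$ and $\rho'$. The pair $(A,A')$ is determined up to a common scalar, and we always take it to have finite order.

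A link amounts to projective extensions of $\rho$ and $\rho'$ with equal factor sets and with equal scalars on the centralizer of $K$. Its existence is therefore the relation $\ge_c$ of the inductive McKay condition [CS4], written in the bimodule form used by Marcus [Mc].

If $\theta\sim\theta'$, with sign $\epsilon$, we call the link *exact* when
$$\mathrm{tr}\,A\equiv\epsilon\,\mathrm{tr}\,A'\qquad\text{whenever }\alpha\in\Gamma_\theta\text{ centralizes }R.$$
It suffices to check this for $\alpha$ of $p'$-order, since passing to $p'$-parts does not change traces modulo $\mathfrak p$.

Suppose that $Y$ is abelian and that $\theta$ and $\theta'$ lie over the same character of $\mathbf Z(K)$. The obstruction to a link is a class in $H^2(Y,\mathbb C^\times)$, and so is given by an alternating form on $Y$. Explicitly, let $(A,A')$ and $(B,B')$ implement $\alpha$ and $\beta$, and write $\beta\alpha\beta^{-1}=c_m\alpha$. Then
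$$BAB^{-1}=t\rho(m)A,\qquad B'A'B'^{-1}=t'\rho'(m)A'$$
for scalars $t,t'$, and the form is $\langle\alpha,\beta\rangle=t/t'$. In particular, a link exists if $Y$ is cyclic.

The following lemma adapts Dade's theory of block extensions [D].

**(2.2) Lemma.** *Suppose that $\theta\sim\theta'$, with sign $\epsilon$.*

(a) *Let $\alpha\in\Gamma_{\theta'}$ centralize $R$, and suppose that it is implemented on $\rho'$ by a matrix $A'$ of finite order with $\mathrm{tr}\,A'\not\equiv0$. Then $\alpha$ fixes $\theta$. If also $\Gamma_\theta=\Gamma_{\theta'}$, $Y$ is abelian and $\alpha^2$ is inner, then $\alpha$ lies in the radical of $\langle\ ,\ \rangle$.*

(b) *Given a link, there are $Y_0\trianglelefteq Y$ and a $Y$-invariant linear character $\nu$ of $Y_0$, of $p'$-order, as follows. For $\alpha\in\Gamma_\theta$ centralizing $R$, we have $\mathrm{tr}\,A\equiv\epsilon\nu(\alpha)\,\mathrm{tr}\,A'$ if $\alpha$ maps into $Y_0$, and otherwise both traces are $\equiv0$. Every element of $Y_0$ is represented by such an $\alpha$ with $\mathrm{tr}\,A\not\equiv0$. If $\nu$ extends to $Y$, there is an exact link.*

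*Proof.* Let $C$ be the centralizer of $R$ in $K\rtimes\Gamma$; it lies in $M\rtimes\Gamma$. Let $\mathcal A$ be the algebra of $\mathbf N_K(R)$-fixed points in $\overline{\mathbb F}_pC$. It is graded by $\Gamma$, with $\mathcal A_\alpha$ spanned by the orbit sums $\hat c$ of the elements $c\in C\cap K\alpha$.

Suppose that $A$ has finite order and implements $\alpha$ on $\rho$. Under $y\alpha\mapsto\rho(y)A$, the $K$-class sum of $c=y\alpha$ maps to the scalar
$$|c^K|\,\mathrm{tr}(\rho(y)A)/\theta(1).$$
This is $\equiv0$ if $c^K$ misses $C$. The Brauer homomorphism kills exactly these class sums, and it maps the others to the basis elements $\hat c$. We thus obtain linear forms $f_A$ on $\mathcal A_\alpha$ satisfying
$$f_A(a)f_B(b)=f_{AB}(ab).$$
Similarly, $\theta'$ gives forms $f'_{A'}$. The hypothesis $\theta^\natural=\theta'^\natural$ says that $f_1=f'_1$.

Let $\Gamma_0$ consist of those $\alpha$ such that $f_1(a^{|\Gamma|})\ne0$ for some $a\in\mathcal A_\alpha$. Lift such an $a$ to a $K$-invariant element $\tilde a$ supported on $K\alpha$, in characteristic zero. Then $\tilde a$ commutes with the central idempotent $e_\theta$, and $\tilde ae_\theta\ne0$. But also $\tilde ae_\theta=\alpha(e_\theta)\tilde a$, so $\alpha$ fixes $\theta$. Likewise it fixes $\theta'$. Hence
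$$\Gamma_0=\{\alpha\in\Gamma_\theta\mid f_A\ne0\}=\{\alpha\in\Gamma_{\theta'}\mid f'_{A'}\ne0\},$$
and this is a group. The first assertion of (a) follows.

Let $(A,A')$ implement $\alpha\in\Gamma_0$, and choose $n$ with $\alpha^n=1$, $A^n=1$ and $A'^n=1$. For $a,b\in\mathcal A_\alpha$,
$$f_A(a)f_A(b)^{n-1}=f_1(ab^{n-1})=f'_{A'}(a)f'_{A'}(b)^{n-1}.$$
So $f_A=\nu(A,A')f'_{A'}$ for a nonzero scalar $\nu(A,A')$. This scalar is multiplicative in the pair, and is unchanged on conjugating by any implementing pair $(B,B')$. Evaluation at $m^{-1}c_m\in C$ shows that $c_m\in\Gamma_0$ and $\nu(\rho(m),\rho'(m))=1$.

In (a) it follows that $t\equiv t'$. Since $t/t'=\pm1$, we have $\langle\alpha,\beta\rangle=1$.

In (b), let $Y_0$ be the image of $\Gamma_0$. Evaluate $\nu$ on the pairs given by the link, and lift its values to $p'$-roots of unity. The congruences follow by evaluating the forms at $\hat\alpha$. If $f_A(\hat c)\ne0$ with $c=y\alpha$, then $c_y\alpha$ is a representative of the required kind. Finally, if $\nu$ extends, multiply the link by the inverse of an extension. ∎

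## 3. Field automorphisms

Let $S$ be a nonabelian simple group of order divisible by $p$, and let $K$ be its largest perfect central extension by a $p'$-group. We say that $S$ is *good* if, for some proper subgroup $M$ of $K$ as above, there is a $\Gamma$-equivariant bijection $\theta\mapsto\theta'$ from $\mathrm{Irr}_{p'}(K)$ onto $\mathrm{Irr}_{p'}(M)$ such that

(i) $\theta\sim\theta'$, and these characters have an exact link;

(ii) every admissible automorphism that fixes $\theta'$ also fixes $\theta$.

**(3.1) Theorem.** *The conclusion of Theorem A holds if every nonabelian simple group of order divisible by $p$ that is involved in $G$ is good.*

Fix an admissible $\sigma$. We need two lemmas. The second shows that Conjecture C supplies all the compatibility with $\sigma$ that is missing from our definition.

**(3.2) Lemma.** *Let $L\trianglelefteq X$, and let $\lambda\in\mathrm{Irr}_{p'}(L)$ be $\sigma$-fixed, with an extension $\hat\lambda$ to $X$. Suppose that the $p$-part $\delta$ of $\det\lambda$ has a $\sigma$-fixed extension to some subgroup of $p'$-index containing $L$. Then $\mu\hat\lambda$ is $\sigma$-fixed for some linear character $\mu$ of $X/L$ of $p$-power order.*

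*Proof.* Compose the given extension of $\delta$ with the transfer and take a suitable power. This gives a $\sigma$-fixed extension $\hat\delta$ to $X$ of $p$-power order. As $p\nmid\lambda(1)$, we can choose $\mu$ so that $\hat\delta$ is the $p$-part of $\det(\mu\hat\lambda)$. Then $(\mu\hat\lambda)^\sigma=\kappa\mu\hat\lambda$ for a unique linear character $\kappa$ of $X/L$, and $\kappa$ has $p'$-order. Since $\sigma$ fixes $\kappa$ and acts with $p$-power order, $\kappa=1$. ∎

**(3.3)Lemma.** *Let $S$ be good. Then $\theta$ is $\sigma$-fixed if and only if $\theta'$ is, and in this case there is a $\sigma$-fixed exact link.*

*Proof.* By [RS, Theorem A], any finite group has as many $\sigma$-fixed irreducible characters of $p'$-degree as any subgroup containing a Sylow normalizer. Applied to $K$ and $M$, this gives the converse of (ii).

Let $\theta$ be $\sigma$-fixed and let $U$ be a Sylow $p$-subgroup of $\Gamma_\theta$. Form $KU$ from $K\rtimes U$ by identifying $r\in R$ with $c_r$. Then $U$ is a Sylow subgroup of $KU$, and its normalizer lies in $MU$.

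The $\sigma$-fixed characters of $p'$-degree of $KU$ and of $MU$ are extensions of $U$-invariant $\sigma$-fixed characters of $K$ and of $M$. Our bijection shows that the latter are equally numerous. Each has either no $\sigma$-fixed extension or exactly $e$ of them, where $e$ is the number of $\sigma$-fixed linear characters of $U/R$. For $K$ the number is always $e$, because $K$ is perfect and we have the canonical extension of [I, Corollary 8.16]. By [RS] again, the same must hold for $M$.

Thus $\theta'$ has a $\sigma$-fixed extension to $MU$. The $p$-part of $\det(\theta\times\overline{\theta'})$ is a power of that of $\det\theta'$. So Lemma 3.2 applies to our exact link, viewed as a character of $(K\times M)\rtimes\Gamma_\theta$ modulo the elements $(m,m)^{-1}c_m$. Multiplication by a character of $p$-power order preserves exactness. ∎

*Proof of Theorem 3.1.* For $N\subseteq H\subseteq G$, write $G\approx H$ if there is a bijection between the $\sigma$-fixed members of $\mathrm{Irr}_{p'}(G)$ and $\mathrm{Irr}_{p'}(H)$ that respects $\sim$. Admissible automorphisms preserve each $\sim$-class and act through a cyclic group. An action of a cyclic group is determined by its numbers of fixed points, so it suffices to prove that $G\approx N$. Let $Z=\mathbf O_{p'}(\mathbf Z(G))$, and work by induction on $|G:Z|$.

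We begin with an observation. If $L\trianglelefteq G$ and $\chi\in\mathrm{Irr}_{p'}(G)$, the $P$-invariant constituents of $\chi_L$ form a single $N$-orbit, of $p'$-size. If $\sigma$ fixes $\chi$, it fixes some member of this orbit, and hence every member. By the Clifford correspondence and (1), we can therefore construct our bijections in the stabilizers of $P$-invariant $\sigma$-fixed characters of $L$, taken up to $N$-conjugacy.

*Step 1. If $Z<L\trianglelefteq G$, then $G\approx LN$.*

Let $\lambda\in\mathrm{Irr}_{p'}(L)$ be $P$-invariant and $\sigma$-fixed, with stabilizer $T$, and put $X=L\mathbf N_T(P)$. We may assume that $T$ or $X$ has a $\sigma$-fixed irreducible character $\tau$ of $p'$-degree over $\lambda$. Then $\lambda$ extends to $LP$, so its obstruction in $H^2(T/L,\mathbb C^\times)$ has $p'$-order.

There is thus a central extension $\hat T$ of $T$ by a $p'$-group $Z_1$, containing $L$ as a normal subgroup, to which $\lambda$ extends. A power of $\det\tau$ extends the $p$-part of $\det\lambda$. By Lemma 3.2, we can take the extension $\hat\lambda$ to be $\sigma$-fixed.

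The irreducible characters of $T$ over $\lambda$ are the products $\hat\lambda\beta$, where $\beta\in\mathrm{Irr}(\hat T/L)$ lies over a certain character of $Z_1$. The same holds for $X$ and its preimage $\hat X$. Now $\hat X/L$ is a Sylow normalizer in $\hat T/L$, and $|T:L|<|G:Z|$. So $\hat T/L\approx\hat X/L$ by induction. The relation $\sim$ preserves the underlying character of $Z_1$, and preimages of elements of $\mathbf C_T(P)$ centralize the corresponding Sylow subgroup of $\hat T$. Multiplying by $\hat\lambda$ gives the required bijection.

By Step 1 and induction, we may assume that $G=LN$, where $L/Z$ is a chief factor. If $L/Z$ is a $p$-group or a $p'$-group, then $G$ is $p$-solvable. For such groups, Turull [T] gives bijections between the height zero characters of Brauer correspondents that commute with $\mathrm{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$ and satisfy the congruence of Conjecture B. So $G\approx N$ by Lemma 2.1. We may therefore assume that $L/Z\cong S^r$ with $S$ good, and the next step completes the induction.

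*Step 2. We have $G\approx H$ for some proper subgroup $H\supseteq N$.*

The group $E=[L,L]$ is a central quotient of $K^r$, and we can arrange that $R^r$ maps onto $P\cap E$. Let $M_E$ be the image of $M^r$. The group $U=\mathbf N_G(P\cap E)$ acts on $K^r$ through $\Gamma\wr S_r$. Put $H=M_EU$, so that $G=EH$, $E\cap H=M_E$ and $N\subseteq H<G$. Taking products gives a $U$-equivariant bijection $\theta\mapsto\theta'$ between the $\sigma$-fixed members of $\mathrm{Irr}_{p'}(E)$ and $\mathrm{Irr}_{p'}(M_E)$.

Choose a $\sigma$-fixed exact link for one member of each $\Gamma$-orbit of $\sigma$-fixed characters in $\mathrm{Irr}_{p'}(K)$. Induce these links to $(K\times M)\rtimes\Gamma$, and let $W$ afford their sum. Then $W^{\otimes r}$ is a module for the wreath product with $S_r$, and its character is $\sigma$-fixed.

Let $\theta\in\mathrm{Irr}_{p'}(E)$ be $P$-invariant and $\sigma$-fixed, with stabilizer $T$. The $\theta\times\overline{\theta'}$-component of $W^{\otimes r}$ is a module for $(E\times M_E)\rtimes U_\theta$ on which $u\in U\cap E$ acts as $(u,u)$ does. It therefore affords a $\sigma$-fixed extension $w$ of $\theta\times\overline{\theta'}$ to
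$$\{(g,h)\in T\times(T\cap H)\mid gE=hE\}.$$

Write this representation as $\mathcal P(g)\otimes\overline{\mathcal P'(h)}$, where $\mathcal P$ and $\mathcal P'$ are projective extensions of $\theta$ and $\theta'$ with the same factor set, whose values are roots of unity. Let $\mathcal Q$ run over the irreducible projective representations of $T/E$ with the inverse factor set. Then
$$\psi=\mathrm{tr}(\mathcal Q\otimes\mathcal P')\ \longmapsto\ \chi=\mathrm{tr}(\mathcal Q\otimes\mathcal P)$$
is a bijection from $\mathrm{Irr}(T\cap H\mid\theta')$ onto $\mathrm{Irr}(T\mid\theta)$ that matches the characters of $p'$-degree. It commutes with $\sigma$, since orthogonality on a coset gives
$$\chi(g)=\frac1{|M_E|}\sum_{h\in H\cap gE}w(g,h)\psi(h).$$

An element $x\in\mathbf C_T(P)$ normalizes each factor of $K^r$ and centralizes its Sylow subgroup. Up to a common root of unity, $(\mathcal P(x),\mathcal P'(x))$ is thus a tensor product of $r$ pairs coming from exact links. Hence $\mathrm{tr}\,\mathcal P(x)\equiv\pm\mathrm{tr}\,\mathcal P'(x)$, with sign independent of $x$, and so $\chi\sim\psi$. ∎

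## 4. Groups of Lie type

**(4.1) Theorem.** *Let $S$ be a simple group of Lie type in characteristic different from $p$, with noncyclic Sylow $p$-subgroups. If $S\ne{}^2F_4(2)'$ and $S$ has no exceptional Schur multiplier, then $S$ is good.*

In this section, $K=\mathbf K^F$ denotes the simply connected group over $\mathbb F_q$. Its center may have order divisible by $p$, but this is harmless. Characters of $p'$-degree are trivial on $\mathbf Z(K)_p$, and a $p'$-automorphism centralizing $R/\mathbf Z(K)_p$ centralizes $R$. So conditions (i) and (ii) pass to the quotient.

Let $\mathbf K\subseteq\tilde{\mathbf K}$ be a regular embedding, with $\tilde K=\tilde{\mathbf K}^F$. Write $\mathrm{Out}(K)=D\rtimes E$, where $D$ consists of the diagonal automorphisms and $E$ of the graph and field automorphisms. Let $d$ be the order of $q$ modulo $p$. There is a Sylow $d$-torus $\mathbf S$ such that $M=\mathbf N_K(\mathbf S)$ contains $\mathbf N_K(R)$ and is $\Gamma$-stable [Ma, §5], [CS1]. Put $\mathbf L=\mathbf C_{\mathbf K}(\mathbf S)$ and $L=\mathbf L^F$, and define $\tilde M$, $\tilde{\mathbf L}$ and $\tilde L$ similarly in $\tilde{\mathbf K}$. For ${}^2F_4$, one uses cyclotomic polynomials over $\mathbb Z[\sqrt2]$, as in [Ma, §8].

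The group $[\mathbf L,\mathbf L]^F$ has $p'$-order, because $\Phi_d$ does not divide its order polynomial. As $R$ is noncyclic, $\Phi_d^2$ divides the order polynomial of $K$. It follows that $\mathbf L$ is a torus for $D_4(q)$, for ${}^3D_4(q)$ and for the exceptional types, except in $E_7$ with $d=4$, where it has type $A_1^3$.

We shall use the bijection $\theta\mapsto\theta'$ by which the inductive McKay condition is verified for $K$. It is obtained from the parametrization in [Ma] and [CS3, §6] by means of [S1, Theorem 2.12]. The verification was completed in [CS4], whose introduction gives the references for each type; see also [RSST, §3] for the construction. The bijection is $\Gamma$-equivariant, and each $\Gamma$-orbit has a member $\theta$ with the following properties.

(M1) Its stabilizer in $\mathrm{Out}(K)$ is $Y=D_\theta\rtimes E_\theta$.

(M2) The characters $\theta$ and $\theta'$ have extensions $\theta_0$ to $J=\tilde K_\theta$ and $\theta_0'$ to $J\cap\tilde M$. They have a link in which, for $y\in\mathbf N_J(R)$, conjugation by $y$ is implemented by the matrices of $y$ in representations affording $\theta_0$ and $\theta_0'$.

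(M3) The irreducible characters $\chi=\theta_0^{\tilde K}$ and $\psi=(\theta_0')^{\tilde M}$ have the same label $(s,\lambda,\eta)$.

In (M3), $s$ is a semisimple element of the dual group $\tilde L^*$, $\lambda$ is a unipotent character of $\mathbf C_{\tilde L^*}(s)$, and $\eta$ is an irreducible character of the relative Weyl group of $\lambda$ in $\mathbf C_{\tilde K^*}(s)$. The Jordan correspondent of $\chi$ is the character labeled $\eta$ in the $d$-Harish-Chandra series of $\lambda$. If $\xi\in\mathrm{Irr}(\tilde L)$ has Jordan label $(s,\lambda)$, then $\psi$ is induced from the product of $\eta$ with an extension of $\xi$ to $\tilde M_\xi$.

We claim that Lusztig restriction satisfies
$${}^*R^{\tilde K}_{\tilde L}(\chi)=\pm\psi_{\tilde L}.\tag{2}$$
The restriction $\psi_{\tilde L}$ is $\eta(1)$ times the orbit sum of $\xi$. By [BMM, Theorem 3.2], the Lusztig restriction of the Jordan correspondent of $\chi$ is $\pm\eta(1)$ times the orbit sum of $\lambda$. The $\tilde K^*$-conjugates of $s$ in $\tilde L^*$ are conjugate under the normalizer of $\tilde{\mathbf L}^*$, by the conjugacy of Sylow $d$-tori. Finally, Jordan decomposition commutes with this Lusztig restriction up to sign. For classical types, this is [GM, Theorem 4.7.2]. For the others, it holds because all class functions on $\tilde L$ are uniform. This proves (2).

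The next lemma turns (2) into a congruence.

**(4.2) Lemma.** *We have $\mathbf C_{\tilde K}(R)\subseteq\tilde L$. If $K\subseteq J\subseteq\tilde K$ and $\phi$ is a character of $J$, then $\phi(x)\equiv{}^*R^J_{J\cap\tilde L}(\phi)(x)$ for all $x\in J\cap\tilde L$.*

*Proof.* Let $Q$ be the Sylow $p$-subgroup of $\mathbf S^F$, so that $Q\subseteq R$. The character group of $\mathbf S$ is a lattice over $\mathbb Z[\zeta_d]$. The group $\tilde M/\tilde L$ acts faithfully on its completion at the prime $(p,F-1)$, and the reduction of this completion modulo $p$ is a quotient of $\mathrm{Irr}(Q)$. As $p$ is odd, the action remains faithful modulo $p$. Thus $\mathbf C_{\tilde M}(Q)=\tilde L$, which gives the first assertion.

It also follows that $\mathbf S$ has trivial relative Weyl group in $\mathbf C_{\mathbf K}^\circ(Q)$. A Sylow $d$-torus with this property is central, and so $\mathbf C_{\mathbf K}^\circ(Q)=\mathbf L$. (For ${}^2F_4$, we have $Q=R$, and its centralizer is the torus $\mathbf L$.)

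Let $\mathbf U$ be the unipotent radical of a parabolic subgroup with Levi complement $\mathbf L$. Lusztig restriction is defined by the Lefschetz numbers of $J\times(J\cap\tilde L)$ on
$$\mathbf X=\{g\in J\mathbf K\mid g^{-1}F(g)\in\mathbf U\}.$$
Partition $\mathbf X$ into stable locally closed pieces according to the subgroup $Q_1=\mathbf C_Q(g^{-1}F(g))$. Then ${}^*R(\phi)$ is a sum of generalized characters $\phi_{Q_1}$, one for each piece. Since $\mathbf C_{\mathbf U}(Q)=1$, the piece with $Q_1=Q$ is $J$, and it contributes the ordinary restriction of $\phi$.

We may assume that $x$ is $p$-regular. If $Q_1<Q$, choose $t\in Q-Q_1$. For every $y\in J$, the $p$-part $(y_p,t)$ of $(y,xt)$ has no fixed point on the piece belonging to $Q_1$. So $(y,xt)$ has Lefschetz number zero there [DL, Theorem 3.2]. Hence $\phi_{Q_1}(x)\equiv\phi_{Q_1}(xt)=0$. ∎

For type D we need a fact about orthogonal groups.

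**(4.3) Lemma.** *Let $V_0$ be an orthogonal space of even dimension over a finite field of odd order. Every $\mu\in\mathrm{Irr}(\mathrm{SO}(V_0))$ is invariant in $\mathrm O(V_0)$ or in the group $\mathrm{CSO}(V_0)$ of proper similitudes.*

*Proof.* The same statement holds for classes. If $y$ has a Jordan block of odd size with eigenvalue $\pm1$, then $y$ stabilizes a nondegenerate subspace of odd dimension. So $y$ commutes with an isometry of determinant $-1$. Otherwise the centralizer of $y$ in the algebraic orthogonal group is connected, and its class is $\mathrm{CSO}(V_0)$-stable by Lang's theorem.

A reflection $\gamma$ and a proper similitude $g$ with nonsquare multiplier act on class functions as commuting involutions. Both negate $\mu-\mu^\gamma-\mu^g+\mu^{\gamma g}$, and each class is fixed by one of them. This function is therefore zero, and so $\mu=\mu^\gamma$ or $\mu=\mu^g$. ∎

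*Proof of Theorem 4.1.* Take $\theta$ as in (M1)–(M3). We first check (ii). This condition is unaffected if we later replace $\theta'$ by a conjugate.

If $\sigma$ fixes $\theta'$, it fixes a constituent of $\theta'_L$, since the number of these is prime to $p$. So $\xi^\sigma$ is the product of $\xi$ with a linear character of $\tilde L/L$. Suppose that $\sigma$ raises the relevant roots of unity to the $k$th power. Then $s^k$ is $\tilde L^*$-conjugate to $sz_0$ for some central $z_0\in\tilde K^*$. The $p$-part of $s$ is central in $\tilde L^*$, because $[\mathbf L,\mathbf L]^F$ is a $p'$-group. Hence $s^k=sz$, where $z$ is the $p$-part of $z_0$.

Let $\hat z$ be the corresponding linear character of $\tilde K/K$. The map $\phi\mapsto\phi^\sigma\hat z^{-1}$ permutes the Lusztig series of $s$. It has $p$-power order and fixes each Deligne–Lusztig character of that series. By Lusztig's classification [GM, Chapter 4], at most four unipotent characters of $\mathbf C_{\tilde K^*}(s)$ have the same multiplicities in all Deligne–Lusztig characters. Since $p\ge5$, we get $\chi^\sigma=\chi\hat z$.

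Thus $\sigma$ acts on the $D$-orbit of $\theta$ as a $p$-element of $D/D_\theta$. This element is trivial outside type A, as $|D|\le4$. In type A, some generalized Gelfand–Graev character of $K$ has inner product $1$ with $\chi_K$, by a theorem of Kawanaka (see [CS3, §4]). That character is induced from a $p'$-subgroup, so it is $\sigma$-fixed. Therefore $\sigma$ fixes one conjugate of $\theta$, and hence fixes $\theta$.

We turn to (i).

*Case 1. Either $D_\theta=D$ or $\mathbf Z(\mathbf L)$ is connected.* This includes type A and the case where $\mathbf L$ is a torus.

We have ${}^*R(\theta_0)=\pm(\theta_0')_{J\cap\tilde L}$. If $J=\tilde K$, this is (2). Otherwise $\tilde L=L\mathbf Z(\tilde L)$ acts trivially on the class functions of $J\cap\tilde L$. Since $\tilde K=K\tilde L$, the restriction of (2) is then $|\tilde K:J|$ times the asserted equation.

By Lemma 4.2, $\theta_0\equiv\pm\theta_0'$ on $\mathbf C_J(R)$. So $\theta\sim\theta'$, and for the link in (M2), the character $\nu$ of Lemma 2.2(b) is trivial on $Y_0\cap D$.

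The group $E$ is abelian or is the direct product of $S_3$ with a cyclic group. So the derived subgroup of $Y/D_\theta$ is trivial, or it has order $3$ and is inverted by an element of $Y$. Being invariant, $\nu$ is trivial on its intersection with the image of $Y_0$. Hence $\nu$ extends to $Y$, and there is an exact link.

*Case 2. $D_\theta<D$ and $\mathbf Z(\mathbf L)$ is disconnected.*

Here $q$ is odd, the type is B, C, D or $E_7$, and $|D|$ is $2$ or $4$. Also $E$ is abelian and $|D_\theta|\le2$, so $Y$ is abelian by (M1).

By (2) and Lemma 4.2, the $D$-orbit sums of $\theta$ and $\theta'$ are congruent up to sign on $\mathbf C_K(R)$. The two orbits have the same size, which is less than $p$. The independence in Lemma 2.1 thus yields $g\in D$ with $\theta\sim\theta''$, where $\theta''=(\theta')^g$. We will show that $\theta''$ has stabilizer $Y$ and has a link with $\theta$. We can then redefine the bijection on this orbit by $\theta\mapsto\theta''$, and Lemma 2.2(b) gives an exact link because $Y$ is abelian.

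If $|D|=2$, then $E$ is cyclic and $\mathrm{Out}(K)$ is abelian. (In untwisted type D we have $q\equiv3 \pmod 4$, so the field automorphisms have odd order.) Thus $\theta$ and $\theta''$ have the same cyclic stabilizer, and we are done.

Now let $|D|=4$, so that $K=\mathrm{Spin}(V)$ is of type D. Let $z\in D$ be the involution induced by $\mathrm{SO}(V)$. We use the following standard facts.

- We have $[D,\mathrm{Out}(K)]=\langle z\rangle$.
- An automorphism $\gamma$ induced by an isometry of determinant $-1$ acts nontrivially on $D$, and $\mathrm{Out}(K)/D\langle\gamma\rangle$ is cyclic.
- If an automorphism acts nontrivially on $D$, then the characters of $\mathbf Z(K)$ that it fixes are trivial on the kernel of $K\to\Omega(V)$.

Write $V=V_1\perp V_0$, where $V_0$ is the fixed space of $\mathbf S$. Then $\mathrm O(V_0)$ is a $p'$-group. The normalizer of $\mathbf S$ in $\mathrm O(V)$ has the form $N_1\times\mathrm O(V_0)$, and its centralizer in $\mathrm{SO}(V)$ is $T_1\times\mathrm{SO}(V_0)$, where $T_1$ is a maximal torus of $\mathrm{SO}(V_1)$.

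The automorphism $z$ is induced by an element of $T_1$, which centralizes $L$, and so $z$ fixes $\theta'^\natural$. If $g$ fixes $\theta'^\natural$, we can take $g=1$ and use (M2). So assume that the stabilizer of $\theta'^\natural$ in $D$ is $\langle z\rangle$ and that $g\notin\langle z\rangle$. In particular, $D_\theta\subseteq\langle z\rangle$.

Suppose for the moment that $\theta''$ has stabilizer $Y$. We claim that $D_\theta$ lies in the radical of the obstruction form of $(\theta,\theta'')$. Let $y\in\mathbf N_J(R)$ and $\beta\in\Gamma_\theta$, and extend $\beta$ to $\tilde K$. The scalar $t'$ in the definition of $\langle y,\beta\rangle$ depends only on the character of $\mathbf Z(\tilde K)$ below $\theta_0'$, and on the linear character $\kappa$ of $J/K$ with $(\theta_0')^\beta=\kappa\theta_0'$. Neither changes when $\theta_0'$ is replaced by $(\theta_0')^g$, because $[g,\beta]$ lies in $D_\theta$. The form of $(\theta,\theta')$ is trivial by (M2), and the claim follows.

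If $Y$ centralizes $D$, then $\theta''$ does have stabilizer $Y$, and $Y/D_\theta$ is cyclic. So the form is trivial, as required.

Suppose finally that $Y$ does not centralize $D$. Then $\theta$ and $\theta''$ are characters of $\Omega(V)$ and of the image of $M$ in it. Choose $\zeta_1\times\zeta_0\in\mathrm{Irr}(N_1\times\mathrm O(V_0))$ over $\theta''$.

We claim that $\zeta_0\ne\zeta_0\cdot\det$. Otherwise the constituents $\mu$ of $\zeta_0$ on $\mathrm{SO}(V_0)$ are $\mathrm{CSO}(V_0)$-invariant, by Lemma 4.3. Since $T_1$ covers $\mathrm{SO}(V)/\Omega(V)$, each constituent of $\theta''_L$ is the restriction of some $\tau\times\mu$ with $\tau\in\mathrm{Irr}(T_1)$. There is a proper similitude with nonsquare multiplier that centralizes $\mathbf S$ and $T_1$. It fixes $\theta''_L$, and hence $\theta''^\natural$. This contradicts our assumption on the stabilizer in $D$.

As $\mathrm O(V_0)$ is a $p'$-group, it follows that $\zeta_0(\gamma)\not\equiv0$ for some $\gamma\in\mathrm O(V_0)$ of determinant $-1$. This element centralizes $R$. Its $M$-class is its $\mathrm O(V_0)$-class, and the sum of this class acts as a scalar in $\zeta_1\times\zeta_0$. So $\theta''$ has an extension to $M\langle\gamma\rangle$ whose value at $\gamma$ is $\theta''(1)\zeta_0(\gamma)/\zeta_0(1)\not\equiv0$.

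By Lemma 2.2(a), $\gamma$ fixes $\theta$ as well as $\theta''$. Thus $\gamma\in Y\cap Y^g$, and so $z=[\gamma,g]\in Y$. It follows that $Y^g=Y$. The radical of the obstruction form now contains $z$, and it contains $\gamma$ by Lemma 2.2(a). Since $Y/\langle z,\gamma\rangle$ is cyclic, the form is trivial. ∎

## 5. The other simple groups

We return to the notation of Section 3 and take $M=\mathbf N_K(R)$. If $R/R'$ is elementary abelian, admissible automorphisms fix every member of $\mathrm{Irr}_{p'}(M)=\mathrm{Irr}(M/R')$. By [RS] they then fix every member of $\mathrm{Irr}_{p'}(K)$, and (ii) is automatic. This applies in cases (b), (c) and (d) below.

**(5.1) Theorem.** *The group $S$ is good in each of the following cases.*

(a) *$R$ is cyclic.*

(b) *$S$ is of Lie type in characteristic $p$.*

(c) *$S$ is alternating.*

(d) *$S$ is sporadic, $R$ is noncyclic and $p\ge11$.*

*Proof.* (a) Koshitani and Späth [KS] verify the inductive Alperin–McKay condition for blocks with cyclic defect groups. Their bijection matches nonexceptional characters with nonexceptional ones, and it matches the exceptional characters according to their labels in $\mathrm{Irr}(R)$. By the proofs of [IN, Theorems 2.1 and 3.1], such a bijection satisfies $\theta\sim\theta'$ and (ii).

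The inductive condition provides a link with the following property. For each $p'$-element $\alpha\in\Gamma_\theta$ centralizing $R$, the associated extensions to $K\rtimes\langle\alpha\rangle$ and $M\rtimes\langle\alpha\rangle$ lie in Brauer corresponding blocks. By Lemma 2.1, this link is exact.

In (b) and (c), we may now assume that $R$ is noncyclic.

(b) By [S1], there is a $\Gamma$-equivariant bijection with links. The centralizer of $R$ in $\mathrm{Aut}(K)$ is a $p$-group, and linked characters have the same central character. So we need only show that $\theta(1)\equiv\pm\theta'(1)$.

With $D$ and $\tilde K$ as in Section 4, put $m=|D:D_\theta|=|D:D_{\theta'}|$. Restriction from $\tilde K$ is multiplicity free, so $m\theta(1)$ is the degree of a member of $\mathrm{Irr}_{p'}(\tilde K)$. For $p\ge5$, such characters are semisimple (see [Ma, Theorem 6.8]). Their degrees are $p'$-parts of indices of connected reductive subgroups of the dual group, and so they are $\equiv\pm1$.

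On the other side, $M$ is a Borel subgroup, and $m\theta'(1)$ is the size of an orbit of a maximally split torus of $\tilde K$ on $\mathrm{Irr}(R/R')$. This size is a product of numbers of the form $q^a-1$, and so it too is $\equiv\pm1$.

(c) Here $K=2.A_n$ with $n\ge10$. Let $X$ be a double cover of $S_n$. Conjecture B holds for $K$ and for $X$, by [F], [Na] and [Gr].

Let $B$ be an $X$-invariant block of $K$ of maximal defect. Let $\delta_k$ be the number of $X$-invariant characters of degree $\pm k$ modulo $p$ in $B$, minus the corresponding number for its Brauer correspondent. By Conjecture B for $K$, the difference for the noninvariant characters is $-\delta_k$. Conjecture B for the blocks of $X$ covering $B$ now gives
$$2\delta_{2k}-\tfrac12\delta_k=0$$
for all $k$. Taking $|\delta_{2k}|$ maximal, we see that every $\delta_k$ is zero.

So there is an equivariant bijection with $\theta\sim\theta'$ on each invariant block. For each pair of blocks interchanged by $X$, choose such a bijection on one and conjugate it to the other. Since $|\mathrm{Out}(K)|=2$, links exist, and Lemma 2.2(b) gives exact ones.

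(d) The only cases are $J_4$ with $p=11$ and the Monster with $p=11$ or $13$. These groups have trivial multiplier and no outer automorphisms, and $\mathbf C_K(R)\subseteq R$. Condition (i) is therefore just Conjecture A, which is verified for them in [IN, §1]. ∎

*Proof of Theorem A.* Among the groups of Lie type with exceptional multiplier, only $G_2(4)$, $\mathrm P\Omega_8^+(2)$, $F_4(2)$ and ${}^2E_6(2)$ have a noncyclic Sylow $p$-subgroup for some $p\ge5$. For these groups and for ${}^2F_4(2)'$, this happens only when $p\le7$. By the classification and Theorems 4.1 and 5.1, every nonabelian simple group of order divisible by $p$ that is involved in $G$ is good. Theorem 3.1 completes the proof. ∎
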